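# Exotic minimal sets of the diagonal group, and irregular orbits for all its subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$ and every closed connected group $A$ of positive diagonal matrices with $\dim A\ge2$, we construct $A$-orbits that are not dense and lie in no proper closed orbit. We do this in $\mathrm{SL}_n(\mathbb R)/\mathrm{SL}_n(\mathbb Z)$ and in a compact quotient of $\mathrm{SL}_n(\mathbb R)$. In the first space the starting point can avoid any countable union of proper subvarieties, and the full diagonal group has uncountably many minimal sets that are locally the product of $\mathbb R^{n-1}$ and a Cantor set. This disproves the corrections to Margulis' orbit closure conjecture proposed by Tomanov and by Lindenstrauss and Shapira.

## 1. Introduction

Let $G=\mathrm{SL}_n(\mathbb R)$, let $\Gamma$ be a lattice, and put $X=G/\Gamma$. Let $D$ be the positive diagonal group and $A\subset D$ a closed connected subgroup. Margulis [Mar] conjectured that every $x\in X$ satisfies one of the following.

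* **(a)** $\overline{Ax}$ is an orbit of a closed connected subgroup.
* **(b)** There are a closed connected $F\supset A$ with $Fx$ closed, and a continuous epimorphism $\phi$ of $F$ onto a Lie group, such that $\phi(F_x)$ is closed and $\phi(A)$ is a one-parameter group without nontrivial Ad-unipotent elements.

### Known results

Let $\sigma$ be the automorphism of $L=\mathbb Q(\sqrt[4]2)$ sending $\sqrt[4]2$ to $-\sqrt[4]2$, and let
$$\Gamma_c=\{\gamma\in \mathrm{SL}_n(\mathbb Z[\sqrt[4]2]) : {}^t\gamma^\sigma\gamma=I\}.$$
This is a cocompact lattice in $G$.

Maucourant [Mau] disproved the conjecture for $n\geq6$. He used a particular $A$ of dimension $n-3$ for $\mathrm{SL}_n(\mathbb Z)$, and one of dimension $n-2$ for $\Gamma_c$. His orbits lie in closed orbits of block diagonal groups. They satisfy a further alternative (c), which involves a quotient of $F$ that is a product of two nontrivial groups.

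For $A=D$ and $\Gamma=\mathrm{SL}_n(\mathbb Z)$, counterexamples were found by Shapira [Sha] and Lindenstrauss–Shapira [LS] when $n=3$, and by Tomanov [To1] when $n\ge4$. Tomanov [To1, To2] also treated Hilbert modular and other noncompact spaces. In compact quotients, the only non-homogeneous $D$-orbit closures I know of are those of Rees' type (see [LW]), which lie in proper closed orbits.

Two corrections of the conjecture have been proposed.

1. Lindenstrauss and Shapira [LS, §1.1] suggested that, for $\mathrm{SL}_n(\mathbb Z)$, the orbit $Dg\Gamma$ is dense for all $g$ outside some countable union of proper subvarieties.
2. Tomanov [To1, Conjecture B] conjectured that either $Dx$ is dense, or $\overline{Dx}\setminus Dx$ lies in finitely many closed orbits of proper reductive subgroups containing $D$. He assumes that every semisimple subgroup of full real rank acts minimally. This holds for $\mathrm{SL}_n(\mathbb R)$, which has no proper such subgroup.

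The recent disproof of the inhomogeneous Littlewood conjecture [IL] gives further non-dense orbits for $n=3$, through the criterion in [Sha]. The lattices attached to that conjecture contain two coordinate vectors, so they are compatible with suggestion 1.

### New results

Call an orbit $Ax$ **strongly irregular** if it is not dense, and $G$ is the only closed subgroup $F$ such that $Fx$ is closed and contains $Ax$.

Such an orbit violates (a). If $\dim A\ge2$, it also violates (b) and (c). Indeed $F$ must be $G$, and a quotient of $G$ is trivial or locally isomorphic to $G$.

Throughout, $\mathcal V$ denotes an arbitrary countable union of proper real algebraic subvarieties of $G$.

**Theorem A.** *Let $n\ge3$, and let $A$ be any nontrivial closed connected subgroup of $D$.*

1. *For $\Gamma=\mathrm{SL}_n(\mathbb Z)$, the set of $g\in G\setminus\mathcal V$ such that $Ag\Gamma$ is strongly irregular is dense in $G$.*
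2. *For $\Gamma=\Gamma_c$, there is a strongly irregular $A$-orbit. For $A=D$ there is one whose closure is a finite union of $D$-orbits.*

So both parts of Maucourant's theorem hold, with a stronger conclusion, for all $n\geq3$ and all $A$ of dimension at least two. For the full torus we prove more, and for all split groups.

**Theorem B.** *Let $\mathbf G$ be a simply connected, almost simple, $\mathbb Q$-split group of rank $r\ge2$, with split maximal torus $\mathbf T$. Let $G=\mathbf G(\mathbb R)$ and $D=\mathbf T(\mathbb R)^\circ$, and let $\Gamma\subset\mathbf G(\mathbb Q)$ be arithmetic. Then $G/\Gamma$ contains uncountably many pairwise disjoint closed $D$-invariant sets $Y$, with dense union, such that:*

1. *every $D$-orbit in $Y$ is dense in $Y$;*
2. *$Y$ meets no closed orbit of a proper closed subgroup containing $D$;*
3. *$Y$ has Hausdorff dimension $r$ and is locally homeomorphic to the product of $\mathbb R^r$ and a Cantor set;*
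4. *$Y$ contains a point $g\Gamma$ with $g\notin\mathcal V$.*

For $\mathrm{SL}_n(\mathbb Z)$ and every $n\ge3$, this refutes both proposed corrections. Properties 3 and 4 contradict the first. For the second, if $x\in Y$ then $Dx$ is not dense, while $\overline{Dx}\setminus Dx$ is nonempty and misses all the closed orbits in question.

There are also explicit examples. Call $g\in G$ **transcendental** if no nonzero element of $\mathbb Q[\mathbf G]$ vanishes at $g$. Write $\Pi(y)=y_1\cdots y_n$, and let $E_{ij}$ be the matrix units.

**Theorem C.** *Let $n\ge3$, and let $(i_k,j_k)$ run periodically through all ordered pairs of distinct indices. For $k_0\ge5$ put*
$$g=\lim_{k\to\infty}(I+2^{-k!}E_{i_kj_k})\cdots(I+2^{-k_0!}E_{i_{k_0}j_{k_0}}).$$
*Then $g$ is transcendental, and $Dg\,\mathrm{SL}_n(\mathbb Z)$ is strongly irregular. Moreover*
$$\inf_{m\in(\mathbb Z+\frac12)^n}|\Pi(gm)|\ge(2^n+\delta(k_0))^{-1},$$
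*where $\delta(k_0)$ is finite and tends to $0$ as $k_0\to\infty$.*

### Method and credits

The main observation is Lemma 3. A divergent orbit can be perturbed along any root so that the *entire* new orbit stays close to two copies of the old one, together with the cusp. The identity behind this is the matrix form of the folding lemma for continued fractions (see [PS]).

Iterated rational perturbation goes back to Khintchine, and was used for divergent orbits by Dani, Weiss [We] and Tamam [Ta]. The intermediate value argument in §4 is inspired by Agin and Weiss [AW]. The stratification in §5.4 parallels the one Tomanov found for locally divergent orbits [To2].

We use the following standard facts. If $F$ is a closed subgroup and $Fx$ is closed, then $F/F_x\to Fx$ is a homeomorphism and $F^\circ x$ is closed. Also, every closed connected subgroup $E$ with $Ex\subset Fx$ lies in $F^\circ$. Hence strong irregularity need only be tested on connected groups $F\supset A$.

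## 2. Transcendental points

Sections 2 and 3 use the setting of Theorem B. The group $G$ is connected and its Lie algebra $\mathfrak g$ is simple. Let $N$ be the normalizer of $\mathbf T$ in $G$, so that $N/D$ is finite.

For each root $\alpha$, fix the corresponding $\mathbb Q$-homomorphism $\mathrm{SL}_2\to\mathbf G$. Denote the images of
$$\begin{pmatrix}1&t\\0&1\end{pmatrix},\quad\begin{pmatrix}1&0\\t&1\end{pmatrix},\quad\begin{pmatrix}s&0\\0&1/s\end{pmatrix},\quad\begin{pmatrix}0&1\\-1&0\end{pmatrix}$$
by $u_\alpha(t)$, $v_\alpha(t)$, $h_\alpha(s)$, $w_\alpha$. Then $w_\alpha\in N$, and for $a\in D$,
$$au_\alpha(t)a^{-1}=u_\alpha(\alpha(a)t),\qquad av_\alpha(t)a^{-1}=v_\alpha(t/\alpha(a)),\qquad \alpha(h_\alpha(s))=s^2.$$

We enlarge $\mathcal V$ so that it contains all non-transcendental elements. An orbit $Ax$ is *divergent* if the map $a\mapsto ax$ is proper.

**Lemma 1.** *Let $g$ be transcendental, $x=g\Gamma$, and $A\subset D$ a nontrivial closed connected subgroup. Suppose $Ax$ is not divergent. If $F\supset A$ is closed and connected and $Fx$ is closed, then $F=G$.*

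*Proof.* The Zariski closure $\mathbf S$ of $A$ is a subtorus of the split torus $\mathbf T$, so it is defined over $\mathbb Q$. Its conjugates generate $\mathbf G$. Let $\mathfrak f_*$ be the sum of the nontrivial weight spaces of $A$ in $\mathfrak f=\operatorname{Lie}F$.

Suppose first that $\mathfrak f_*=0$, so that $F$ centralizes $\mathbf S$. Let $\gamma\in\Gamma$ satisfy $g\gamma g^{-1}\in F$. The set of $h$ such that $h\gamma h^{-1}$ centralizes $\mathbf S$ is $\mathbb Q$-closed and contains $g$, so it is all of $\mathbf G$. Hence $\gamma$ is central. Thus $F_x$ is finite and the orbit map $F\to X$ is proper. Then $Ax$ diverges, a contradiction.

So $\mathfrak f_*\neq0$. Let $\mathfrak h$ be the real span of $\mathfrak g(\mathbb Q)\cap\operatorname{Ad}(g^{-1})\mathfrak f$. A weight vector $\xi\in\mathfrak f_*$ is nilpotent, so $U=\exp(\mathbb R\operatorname{Ad}(g^{-1})\xi)$ is unipotent.

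By Ratner's theorem [Ra] and [Shah, Proposition 3.2], the closure of $U\Gamma/\Gamma$ is $\mathbf H(\mathbb R)^\circ\Gamma/\Gamma$, where $\mathbf H$ is the smallest $\mathbb Q$-subgroup containing $U$. Since $g^{-1}Fx$ is closed, $\mathbf H(\mathbb R)^\circ\subset g^{-1}Fg$. Therefore $\operatorname{Ad}(g^{-1})\xi\in\operatorname{Lie}\mathbf H(\mathbb R)\subset\mathfrak h$. This proves
$$\mathfrak f_*\subset\operatorname{Ad}(g)\mathfrak h\subset\mathfrak f.$$

As $A$ acts trivially on $\mathfrak f/\mathfrak f_*$, the space $\operatorname{Ad}(g)\mathfrak h$ is $\mathbf S$-invariant. For the fixed rational subspace $\mathfrak h$, this is a $\mathbb Q$-closed condition on $g$. So every conjugate of $\mathbf S$ preserves $\mathfrak h$. Thus $\mathfrak h$ is a nonzero ideal, and $F=G$. ∎

Put $\partial_\alpha f(h)=\frac{d}{dt}\big|_{t=0}f(u_\alpha(t)h)$. The root vectors generate $\mathfrak g$, and $G$ is connected. By analyticity:

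$(*)$ If a polynomial $f$ and all its iterated derivatives $\partial_{\alpha_1}\cdots\partial_{\alpha_m}f$ vanish at one point, then $f=0$ on $G$.

**Lemma 2.** *Let $\Omega$ be a complete metric space, $p:\Omega\to G$ a continuous map, and $\mathcal R\subset\Omega$ a dense set. Suppose that for every $z\in\mathcal R$ and every root $\alpha$ there are $z_m\to z$ in $\Omega$ with $p(z_m)=u_\alpha(t_m)p(z)$ and $0\ne t_m\to0$. Then $p^{-1}(\mathcal V)$ is meagre.*

*Proof.* Suppose a polynomial $f$ vanishes on $p(O)$, where $O$ is open and nonempty. By hypothesis $\partial_\alpha f$ vanishes on $p(O\cap\mathcal R)$, hence on $p(O)$. Induction and $(*)$ give $f=0$. So the preimage of each proper subvariety is closed and has empty interior. ∎

## 3. Folding, and the proof of Theorem B

Let $g\in\mathbf G(\mathbb Q)$ and $x=g\Gamma$. The orbit map $N\to X$, $b\mapsto bx$, is proper. To see this, take a $\Gamma$-invariant lattice $\mathfrak g_{\mathbb Z}\subset\mathfrak g(\mathbb Q)$. Then $\operatorname{Ad}(g)\mathfrak g_{\mathbb Z}$ contains a nonzero vector in each root space. As $a\to\infty$ in $D$ we have $\min_\alpha\alpha(a)\to0$, so the shortest nonzero vector of $\operatorname{Ad}(ag)\mathfrak g_{\mathbb Z}$ tends to zero.

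Let $X^+=X\cup\{\infty\}$ be the one-point compactification. Let $\mathcal H$ be the compact space of its nonempty closed subsets, with a Hausdorff metric. For rational $g$ put
$$Z(g)=Nx\cup\{\infty\}\in\mathcal H .$$

Fix a root $\alpha$ and omit it from the notation. Put $n_M=h(1/M)w\in N$. Then
$$u(1/M)\,v(-M)=v(M)\,n_M=n_M\,u(-1/M),$$
since all three products are the image of $\left(\begin{smallmatrix}0&1/M\\-M&1\end{smallmatrix}\right)$.

The group $g\Gamma g^{-1}$ is arithmetic, so there is an integer $q\geq1$ with $v(q)x=x$. For positive $M\in q\mathbb Z$ we obtain
$$x_M:=u(1/M)x=v(M)\,n_Mx=n_M\,u(-1/M)x.\tag{1}$$

**Lemma 3 (folding).** *As $M\to\infty$ in $q\mathbb Z$, we have $Z(u(1/M)g)\to Z(g)$ in $\mathcal H$.*

*Proof.* Each $bx$ with $b\in N$ is the limit of $bx_M$. It remains to show that if $b_Mx_M\to y\in X$ along a subsequence, with $b_M\in N$, then $y\in Nx$.

Since $N/D$ is finite, we may assume $b_M=a_M\in D$. Put $\rho_M=\alpha(a_M)$. After passing to a further subsequence, one of two cases holds.

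*Case $\rho_M\le M$.* Here $a_Mx_M=u(\rho_M/M)\,a_Mx$. The first factor is bounded, so $a_Mx$ stays in a compact set. By properness $a_M$ is bounded. Hence $\rho_M/M\to0$, and $y\in Nx$.

*Case $\rho_M>M$.* By (1), $a_Mx_M=v(M/\rho_M)\,a_Mn_Mx$. Again the first factor is bounded, so properness shows that $a_Mn_M$ is bounded. Therefore $\alpha(a_Mh(1/M))=\rho_M/M^2$ is bounded away from zero. Hence $M/\rho_M\to0$, and $y\in Nx$. ∎

### A Baire space of invariant sets

Let $\mathcal R=\{(g,Z(g)):g\in\mathbf G(\mathbb Q)\}$, and let $\Omega$ be its closure in $G\times\mathcal H$. For every $(g,Z)\in\Omega$, the set $Z$ is $N$-invariant and contains $g\Gamma$ and $\infty$, since these are closed conditions.

Fix a Riemannian distance $d$ on $X$ and increasing compact sets $K_k$ whose interiors cover $X$. Consider the following conditions on $(g,Z)\in\Omega$.

* $(\mathrm I_k)$ For all $y,z\in Z\cap K_k$ there is $b\in N$ with $d(by,z)<1/k$.
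* $(\mathrm{II}_k)$ The set $Z\cap K_k$ is covered by finitely many open balls whose radii satisfy $\sum\rho_i^{\,r+1/k}<1/k$.
* $(\mathrm{III}_{k,\alpha})$ For some $M>k$ we have $d(w_\alpha^{-1}h_\alpha(M)g\Gamma,\,g\Gamma)<1/k$.

*Each condition is open.* The first says that $Z\times Z$ misses a certain compact subset of $K_k\times K_k$. For a fixed family of balls, the second says that $Z$ misses a compact set. The third is clearly open.

*Each condition is dense.* The first two hold on all of $\mathcal R$, because $Z(g)\cap X$ is a single proper orbit of the $r$-dimensional group $N$. For the third, Lemma 3 gives
$$\big(u_\alpha(1/M)g,\ Z(u_\alpha(1/M)g)\big)\longrightarrow(g,Z(g))\tag{2}$$
for each rational $g$. By (1), $w_\alpha^{-1}h_\alpha(M)x_M=u_\alpha(-1/M)x$. This point and $x_M$ both tend to $x$. So the pairs on the left of (2) satisfy $(\mathrm{III}_{k,\alpha})$ for large $M$.

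By (2), Lemma 2 applies to the projection $\Omega\to G$. Hence a residual set of pairs $(g,Z)\in\Omega$ satisfy all these conditions and have $g\notin\mathcal V$. Call such pairs *good*. Their first coordinates are dense in $G$, since $\mathbf G(\mathbb Q)$ is dense.

### Proof of Theorem B

Let $(g,Z)$ be good. Put $x=g\Gamma$, $Z'=Z\cap X$ and $Y=\overline{Dx}\subset Z'$. Property 4 holds by construction. By (III), for every root $\alpha$,
$$h_\alpha(M)x\to w_\alpha x\quad\text{along some sequence }M\to\infty.\tag{3}$$
In particular $Dx$ is not divergent.

*Property 1.* By (I), every $N$-orbit in $Z'$ is dense in $Z'$. Let $y\in Y$. Then $Z'$ is a finite union of $N$-translates of $\overline{Dy}$, so $\overline{Dy}$ has nonempty interior in $Z'$. This interior is contained in $Y$, so it meets $Dx$. Hence $\overline{Dy}=Y$.

*Property 2.* Suppose $Y$ meets a closed orbit of a closed group $F\supset D$. By property 1 that orbit contains $x$. Lemma 1 gives $F=G$.

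*Property 3.* By (II), $\dim_H Y\le r$. Equality holds because $Y$ contains a $D$-orbit.

Near $y\in Y$, use the coordinates $(a,\xi)\mapsto a\exp(\xi)y$. Here $a$ ranges over a small open ball $B\subset D$, and $\xi$ over a small open ball in a complement of $\operatorname{Lie}D$. In these coordinates $Y=B\times C$, with $C$ locally compact. Since $r+\dim_HC\le\dim_H(B\times C)\leq r$, the set $C$ has dimension zero and is totally disconnected.

If $C$ had an isolated point, some $D$-orbit would be open in $Y$. By property 1 it would equal $Y$, and so be closed, contradicting property 2. Thus a compact open neighbourhood of $0$ in $C$ is a Cantor set.

*The family of sets $Y$.* Their union is dense, and distinct ones are disjoint by property 1. If $(g,Z_0)$ is good, then $Z_0$ contains a non-divergent orbit. So the closed set $\{(g',Z)\in\Omega:Z=Z_0\}$ misses $\mathcal R$ and is nowhere dense. By Baire's theorem, uncountably many $Z$ occur in good pairs. Since $Z=NY\cup\{\infty\}$, uncountably many $Y$ occur. ∎

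## 4. Proof of Theorem A(1)

Now $G=\mathrm{SL}_n(\mathbb R)$ and $\Gamma=\mathrm{SL}_n(\mathbb Z)$. The roots are pairs $\alpha=(i,j)$, with $u_\alpha(t)=I+tE_{ij}$.

Suppose first that $A$ contains a group $h_\alpha(\mathbb R_{>0})$. For a good pair $(g,Z)$, the orbit $Ag\Gamma$ is not dense, and by (3) it is not divergent. Lemma 1 finishes the proof in this case.

Assume from now on that $A$ contains none of these groups. Let $\ell(x)$ be the length of a shortest nonzero vector of the lattice $x$, and put $|a|=\max_i|\log a_i|$.

Fix any $g_0\in\mathrm{SL}_n(\mathbb Q)$. Its orbit diverges, so we can choose $R>0$ such that the function
$$\psi(g)=\sup\{\ell(ag\Gamma):a\in A,\ |a|\ge R\}$$
satisfies $\psi(g_0)<\frac12$. This function is lower semicontinuous.

If $\psi(g)\le\frac12$, then $Ag\Gamma$ is not dense, because only a compact piece of the orbit can meet the nonempty open set $\{\ell>\frac12\}$. By Moore's ergodicity theorem almost every $A$-orbit is dense. So $\{\psi>\frac12\}$ is open and dense in $G$.

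**Lemma 4.** *For rational $g$ and every root $\alpha$, the function $t\mapsto\psi(u_\alpha(t)g)$ is continuous.*

*Proof.* Let $\alpha=(i,j)$. There is an integer $q\geq1$, independent of $t$, such that the lattice $u_\alpha(t)g\mathbb Z^n$ and its dual both contain $qe_k$ for all $k\ne i,j$.

By Mahler's criterion the set $\{\ell\ge\delta\}$ is compact. Thus $\ell(au_\alpha(t)g\Gamma)\ge\delta$ bounds both $a_k$ and $a_k^{-1}$ for $k\neq i,j$, independently of $t$. By our assumption on $A$, the linear map $\log a\mapsto(\log a_k)_{k\ne i,j}$ is injective on $\operatorname{Lie}A$. So $a$ is bounded.

Hence $\ell(au_\alpha(t)g\Gamma)\to0$ as $a\to\infty$ in $A$, uniformly in $t$. Continuity of the supremum follows. ∎

Let $\mathcal R=\{g\in\mathrm{SL}_n(\mathbb Q):\psi(g)<\frac12\}$, and let $\Omega$ be its closure in $G$. Then $\psi\le\frac12$ on $\Omega$. By Lemmas 4 and 2, $\Omega\cap\mathcal V$ is meagre in $\Omega$.

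We claim that for each $k>R$ the open set
$$O_k=\{g\in\Omega:\ \ell(ag\Gamma)>\tfrac14\text{ for some }a\in A\text{ with }|a|>k\}$$
is dense in $\Omega$.

Let $g\in\mathcal R$, and choose $c$ with $\max(\frac14,\psi(g))<c<\frac12$. Let $W$ be any neighbourhood of $g$ in $G$ small enough that
$$\ell(ah\Gamma)<c\qquad(h\in W,\ a\in A,\ R\le|a|\le k).\tag{4}$$

By Gaussian elimination there are roots $\alpha_1,\dots,\alpha_m$ such that
$$\Phi(t)=u_{\alpha_m}(t_m)\cdots u_{\alpha_1}(t_1)g$$
maps $\mathbb R^m$ onto $G$. By Sard's theorem and analyticity, $\Phi$ is a submersion on a dense open set. Choose an open cube centred at $0$ whose image lies in $W$. That image has nonempty interior, so the cube contains a rational point $t$ with $\psi(\Phi(t))>\frac12$.

Join $0$ to $t$ by changing the coordinates $t_1,\dots,t_m$ one at a time, in this order. The image of this path lies in $W$ and consists of arcs $s\mapsto u_\alpha(s)h$ with $h$ rational. Along it $\psi$ is continuous by Lemma 4, and rational matrices are dense.

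By the intermediate value theorem, some rational $h\in W$ satisfies $c<\psi(h)<\frac12$. Then $h\in\mathcal R$, and (4) shows that $h\in O_k$. This proves the claim.

By Baire's theorem, $\bigcap_kO_k\setminus\mathcal V$ has points arbitrarily close to $g_0$. Their orbits are neither dense nor divergent, so they are strongly irregular by Lemma 1. As $g_0$ was an arbitrary rational matrix, Theorem A(1) follows. ∎

## 5. Proof of Theorem A(2)

Let $\Gamma=\Gamma_c$. It is a lattice by [Mau, §3.5]. Write $P^*={}^tP^\sigma$ for matrices over $L$.

The embedding $\tau:L\to\mathbb C$ with $\tau(\sqrt[4]2)=i\sqrt[4]2$ carries $\sigma$ to complex conjugation. So $\tau(\Gamma)\subset\mathrm{SU}(n)$, and the Hermitian form $v^*w$ on $L^n$ is anisotropic. In particular $\Gamma$ has no nontrivial unipotent elements, and $X$ is compact.

### 5.1 The point

Write $i\sim j$ if $a_i=a_j$ for all $a\in A$. There are at least two classes. Let $J$ be a set of representatives. For each $l\notin J$, choose $k(l)\in J$ with $k(l)\not\sim l$.

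The Zariski closure $\mathbf S$ of $A$ is defined over $\mathbb Q$. So its Lie algebra contains a rational matrix $H=\operatorname{diag}(H_1,\dots,H_n)$ with $H_i=H_j$ exactly when $i\sim j$.

**Lemma 5.** *There is $b\in\mathrm{SL}_n(L)$ such that, for $B=b^*b$, the matrices*
$$H,\qquad B^{-1}HB,\qquad E_{k(l)l},\qquad B^{-1}E_{lk(l)}B\qquad(l\notin J)\tag{5}$$
*generate the Lie algebra $\mathfrak{sl}_n$.*

*Proof.* The pairs $(s^\sigma,s)$ with $s\in L$ are dense in $\mathbb R^2$. Since elementary matrices generate $G$, the pairs $(b^\sigma,b)$ are dense in $G\times G$. Hence the matrices $b^*b$ are dense in $G$. Generating $\mathfrak{sl}_n$ is an open condition on tuples, so it suffices to find one $B\in G$ that works.

Let $m\in J$ maximize $H_m$, and put $W=\sum_{j\in J\setminus\{m\}}(E_{mj}+E_{jm})$. The eigenvalues $\pm(H_m-H_j)$ of $\operatorname{ad}H$ on these summands are distinct and nonzero. So the algebra generated by $H$ and $W$ contains each summand. Together with the $E_{k(l)l}$ and $E_{lk(l)}$, these generate $\mathfrak{sl}_n$, since the corresponding graph on $\{1,\dots,n\}$ is connected.

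Write $W=[H,\Xi]$ with $\Xi\in\mathfrak{sl}_n(\mathbb R)$, and take $B=\exp(s\Xi)$. As $s\to0$,
$$(B^{-1}HB-H)/s\to W,\qquad B^{-1}E_{lk(l)}B\to E_{lk(l)}.$$
So the matrices (5) generate for small $s\ne0$. ∎

Choose real numbers $t_l$, for $l\notin J$, which together with $1$ are linearly independent over $L$. Put
$$\omega=I+\sum_{l\notin J}t_lE_{k(l)l},\qquad g=\omega b^{-1},\qquad x=g\Gamma .$$
Let $b_1,\dots,b_n$ be the columns of $b$. Then $gb_j=e_j$ for $j\in J$.

### 5.2 The orbit is not dense

For $j\in J$ let $P_j=b_jb_j^*$. Consider the conjugates $P=\gamma P_j\gamma^{-1}$ with $\gamma\in\Gamma$. They have bounded denominators, they satisfy $P^\sigma={}^tP$, and the matrices $\tau(P)$ are bounded. So a bound on the real matrix $P$ bounds all Galois conjugates of its entries. Thus each bounded subset of $M_n(\mathbb R)$ contains only finitely many such $P$.

The matrix $gP_jg^{-1}$ is zero outside row $j$. If $a\in D$ and $a_j=\min_ia_i$, conjugation by $a$ does not increase the absolute value of any of its entries. All these conjugates therefore lie in one compact set $C_j$ of matrices supported in row $j$. Put
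$$\Sigma_j=\{h\in G:\ h\gamma P_j\gamma^{-1}h^{-1}\in C_j\text{ for some }\gamma\in\Gamma\}.$$
This set is right $\Gamma$-invariant, and it is closed by the finiteness above. It has measure zero, because each $h\in\Sigma_j$ satisfies $h\gamma b_j\in\mathbb Re_j$ for some $\gamma$.

Every $a\in A$ has its smallest entry at some index in $J$. Hence $Ax\subset\bigcup_{j\in J}\Sigma_j/\Gamma$, and $Ax$ is not dense.

### 5.3 The orbit lies in no proper closed orbit

Let $F\supset A$ be closed and connected, with $Fx$ closed. Then $\Delta=F'\cap\Gamma$ is a cocompact lattice in $F'=g^{-1}Fg$. Let $\mathbf M$ be the Zariski closure of $\Delta$ in $\mathrm{SL}_n$.

The usual Borel density argument shows that $g^{-1}Ag\subset\mathbf M(\mathbb R)$. Namely, write $\mathbf M$ as the stabilizer of a line $[v]$ in a rational representation, and consider the equivariant map $h\Delta\mapsto h[v]$ on $F'/\Delta$. An element $a\in g^{-1}Ag$ acts diagonalizably with positive eigenvalues, so its recurrent points in projective space are fixed. By Poincaré recurrence on $F'/\Delta$ and continuity, $a$ fixes the whole image, including $[v]$.

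The group $\mathbf M$ is defined over $L$. Since $\Delta^\sigma={}^t\Delta$, its Lie algebra $\mathfrak m\subset\mathfrak{sl}_n(L)$ is stable under $*$. Hence $\mathfrak m_0=b^{-1}\mathfrak mb$ is stable under $P\mapsto B^{-1}P^*B$.

As $\mathbf M$ contains $g^{-1}\mathbf Sg$, the space $\mathfrak m_0\otimes_L\mathbb R$ contains
$$\omega^{-1}H\omega=H+\sum_{l\notin J}t_l(H_{k(l)}-H_l)E_{k(l)l}.$$
By the choice of the $t_l$, the algebra $\mathfrak m_0$ contains $H$ and each $E_{k(l)l}$. It therefore contains all the matrices (5), and $\mathbf M=\mathrm{SL}_n$.

Now $\Delta$ is Zariski dense and normalizes the nonzero algebra $\operatorname{Lie}F'$. So $F=G$, and $Ax$ is strongly irregular.

### 5.4 The closure when $A=D$

Here $J=\{1,\dots,n\}$ and $g=b^{-1}$. Let $\pi=(I_1,\dots,I_s)$ be an ordered partition of $\{1,\dots,n\}$.

For $i\in I_k$, let $b_i^\pi\in L^n$ be the component of $b_i$ orthogonal, for the Hermitian form, to all $b_j$ in earlier blocks. The resulting matrix is $b^\pi=bu_\pi$, where the $(j,i)$ entry of $u_\pi-I$ vanishes unless $j$ lies in an earlier block than $i$. Put $x_\pi=(b^\pi)^{-1}\Gamma$, so that $x=u_\pi x_\pi$. We show that
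$$\overline{Dx}=\bigcup_\pi Dx_\pi .\tag{6}$$

Let $D_\pi\subset D$ consist of the matrices that are constant on each block. The unit $\varepsilon=3+2\sqrt2+\sqrt[4]2\,(2+2\sqrt2)$ satisfies $\varepsilon\varepsilon^\sigma=1$. Suppose the entries of $a\in D_\pi$ are integer powers of $\varepsilon$. Then $b^\pi a(b^\pi)^{-1}$ preserves the Hermitian form, because columns of $b^\pi$ in different blocks are orthogonal. Some positive power of it lies in $\Gamma$, because $\varepsilon$ has finite order modulo every nonzero integer. So the stabilizer of $x_\pi$ in $D_\pi$ is cocompact.

Choose $a$ in this stabilizer with strictly increasing block values. Then $a^mx=(a^mu_\pi a^{-m})x_\pi\to x_\pi$. This proves the inclusion $\supset$ in (6).

Conversely, take any sequence $a^{(m)}\in D$. Pass to a subsequence along which all ratios of entries converge in $[0,\infty]$. Group together indices whose ratio has a finite positive limit, and order the groups by increasing size of the entries. For the resulting $\pi$,
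$$a^{(m)}u_\pi(a^{(m)})^{-1}\to I,$$
and $a^{(m)}$ stays within bounded distance of the stabilizer of $x_\pi$. So every limit point of $a^{(m)}x$ along this subsequence lies in $Dx_\pi$. This proves (6), and with it Theorem A(2). ∎

## 6. Proof of Theorem C

Put $M_k=2^{k!}$, $Q_k=M_k^2$ and $\alpha_k=(i_k,j_k)$. Let $g_{k_0-1}=I$ and $g_k=u_{\alpha_k}(1/M_k)g_{k-1}$. Then $Q_kg_k$ and $Q_kg_k^{-1}$ are integral, and $\|g-g_k\|=O(1/M_{k+1})$.

*Transcendence.* Let $f$ be an integer polynomial of degree $e$ with $f(g)=0$. Then $f(g_k)\in Q_k^{-e}\mathbb Z$ and $f(g_k)=O(1/M_{k+1})$. So $f(g_k)=0$ for all large $k$.

By Rolle's theorem, $\partial_{\alpha_k}f$ vanishes somewhere on the root arc from $g_{k-1}$ to $g_k$. Each root occurs infinitely often, so $\partial_\alpha f(g)=0$ for every $\alpha$. Induction and $(*)$ give $f=0$ on $G$.

*The lower bound.* Let $\Lambda_k=g_k(\mathbb Z+\frac12)^n$ and $\nu_k=\inf_{\Lambda_k}|\Pi|$. Then $\nu_{k_0-1}=2^{-n}$.

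Suppose $\nu_{k-1}>0$. All coordinates of points of $\Lambda_{k-1}$ are then nonzero integer multiples of $\eta=1/(2Q_{k-1})$. Write $M=M_k$ and $\alpha=\alpha_k=(i,j)$. Since $k\ge5$, the integer $2Q_{k-1}^2$ divides $M$. So $g_{k-1}^{-1}v_\alpha(M)g_{k-1}$ is integral and congruent to $I$ modulo $2$. Therefore $v_\alpha(M)$ preserves $\Lambda_{k-1}$.

For $y\in\Lambda_{k-1}$, put $y'=v_\alpha(M)y\in\Lambda_{k-1}$ and $z=u_\alpha(1/M)y\in\Lambda_k$. Then $y_j'=y_j+My_i$ and $z_i=y'_j/M$, and the other coordinates are unchanged. It follows that
$$\frac1{\Pi(z)}=\frac1{\Pi(y)}-\frac1{\Pi(y')}.$$
One of $|y_j|$ and $|y'_j|$ is at least $M\eta/2$. So one of $|\Pi(y)|$ and $|\Pi(y')|$ is at least $M\eta^n/2$. Hence
$$\frac1{\nu_k}\le\frac1{\nu_{k-1}}+\frac{2(2Q_{k-1})^n}{M_k}.$$
Letting $k\to\infty$ for each fixed $m\in(\mathbb Z+\frac12)^n$ gives the stated bound, with
$$\delta(k_0)=\sum_{k\ge k_0}2^{\,n+1+2n(k-1)!-k!}.$$

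*Strong irregularity.* For $c>0$, consider the unimodular lattices having a translate on which $|\Pi|\ge c$. They form a closed $D$-invariant set. This set is proper, since for $n\geq3$ almost every lattice has inhomogeneous minimum zero [Sha]. So the orbit of $g\mathbb Z^n$ is not dense.

By a theorem of Margulis [TW, Appendix], the $D$-orbit of $g\mathbb Z^n$ diverges only if $g$ is a diagonal matrix times a rational matrix. A transcendental $g$ is not of this form. Lemma 1 completes the proof. ∎
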